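\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\dx}{\,{\rm d}x}
\newcommand{\dy}{\,{\rm d}y}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\e}{\varepsilon}
\newcommand{\tbl}{T_{\rm b}}
\newcommand{\wk}{\rightharpoonup}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cB}{\overline{B}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[Prescribed concentration of mass in chemotaxis]{Blowup with prescribed concentration of mass\\ for general and $N$-symmetric solutions\\ of the Keller--Segel system}
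\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
All configurations of point masses which are formed at the blowup time by solutions of the planar Keller--Segel system are determined, for each total mass $M$ and each order $N\ge1$ of rotational symmetry. In particular, every multiple of $8\pi$ less than $M$ can concentrate at a single point; so far only $8\pi$ and $16\pi$ were known to occur. It follows that the $8\pi$ concentration theorem of Biler, Karch and Zienkiewicz for $N$-symmetric solutions holds if and only if $M\le 8\pi N$. The proof combines a degree argument with the continuity of the blowup time with respect to arbitrary nonnegative integrable data, which is established using local moments.
\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with singularities of solutions of the parabolic-elliptic Keller--Segel system on the plane
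\begin{align}
u_t-\Delta u+\nabla\cdot(u\nabla v)&=0,\label{equ}\\
\Delta v+u&=0,\label{eqv}\\
u(x,0)&=u_0(x)\ge0.\label{ini}
\end{align}
The unknown $u$ is a density of cells, $v$ is the concentration of the attractant they produce, and \eqref{eqv} means that $\nabla v=-\frac1{2\pi}\frac{x}{|x|^2}\ast u$. Every $0\le u_0\in L^1(\R^2)$ generates a unique solution on a maximal interval $[0,\tbl)$. Its mass $M=\int u_0\dx$ is conserved, and $\tbl<\infty$ exactly when $M>8\pi$, see \cite{W}. In that case $u(t)$ converges weakly, as $t\to\tbl$, to a measure $u(\tbl)$ of mass $M$, which we call the {\em blowup measure}. Its atoms are the blowup points of $u$, and the rest of it is an integrable function, cf.\ \cite{S,CLW}. We ask which atoms can appear.

Identify $\R^2$ with $\C$, fix an integer $N\ge1$ and put $\omega={\rm e}^{2\pi i/N}$. A function or a measure is {\em $N$-symmetric} if it is invariant under the rotation $x\mapsto\omega x$. This property is preserved by the evolution, and for $N=1$ it is no restriction. Biler, Karch and Zienkiewicz proved in \cite[Th.~1.3, Cor.~1.4]{BKZ} that if $M/N$ is smaller than an unspecified constant, then an $N$-symmetric solution concentrates mass at most $8\pi$ at the origin, and exactly $8\pi$ if its second moment is finite.

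For general solutions, the mass of each atom is an integer multiple of $8\pi$. This quantization is due to Suzuki, see \cite{S} and his later work quoted in \cite{CLW,CGMN2}. Another proof was given by Chen, Li and Wang \cite{CLW}. Much less is known in the opposite direction. Solutions with one atom of mass $8\pi$ are described in \cite{HV,RS,CGMN1}. Buseghin, D\'avila, del Pino and Musso \cite{BDPM} obtained atoms of mass $8\pi$ at $k$ given points, for $M$ slightly above $8\pi k$. Heavier atoms were predicted formally by Seki, Sugiyama and Vel\'azquez \cite{SSV}. The only rigorous example we know of is the $2$-symmetric solution with an atom of mass $16\pi$ constructed by Collot, Ghoul, Masmoudi and Nguyen \cite{CGMN2}; see also the recent review in \cite{BC}.

Our main result answers the question completely.

\begin{theorem}[Blowup with prescribed concentration of mass]\label{main}
Let $N\ge1$ and $M>8\pi$. A measure $\sigma$ is the atomic part of $u(\tbl)$ for some $N$-symmetric initial condition $0\le u_0\in L^1(\R^2)$ of mass $M$ if and only if
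$$\sigma=8\pi\sum_{a\in\R^2}k(a)\,\delta_a$$
with nonnegative integers $k(a)$ such that
\begin{equation}\label{adm}
k(\omega a)=k(a),\qquad k(0)\equiv0\ \text{or}\ 1\pmod N,\qquad 0<8\pi\sum_a k(a)<M.
\end{equation}
Each such $\sigma$ is attained by a smooth, compactly supported $u_0$.
\end{theorem}

For $N=1$ only the last condition in \eqref{adm} remains. Thus, given any distinct points $a_1,\dots,a_n$, any positive integers $k_1,\dots,k_n$ and any $M>8\pi\sum k_j$, there is a solution of mass $M$ which concentrates mass $8\pi k_j$ at $a_j$ for each $j$, and nowhere else. For $N\ge2$ we obtain the optimal form of the result of \cite{BKZ}.

\begin{corollary}[Optimal condition for the $8\pi$ concentration]\label{sharp}
Let $N\ge2$. If $8\pi<M\le8\pi N$, then for every $N$-symmetric solution of mass $M$ the atomic part of $u(\tbl)$ equals $8\pi\delta_0$. For every $M>8\pi N$ there is an $N$-symmetric solution of mass $M$ for which it equals $8\pi N\delta_0$.
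\end{corollary}

\begin{remark}
The essentially new part of Theorem \ref{main} is the sufficiency of \eqref{adm}. The necessity, and with it the first half of Corollary \ref{sharp}, is close to the description of rescaled limits in \cite{S,CLW}; we include a short proof. Our existence proof is topological. Unlike the constructions in \cite{BDPM,CGMN2}, it gives no blowup rates.
\end{remark}

The analytic basis of Theorem \ref{main} is our second result, in which no symmetry and no closeness to a special solution is assumed.

\begin{theorem}[Continuity of the blowup time and measure]\label{cont}
Let nonnegative initial data $u_0^n$ converge in $L^1(\R^2)$ to $u_0$ with $\int u_0\dx>8\pi$. Then the blowup times $\tbl^n$ of the corresponding solutions $u^n$ converge to $\tbl$, and the measures $u^n(\tbl^n)$ converge weakly to $u(\tbl)$.
\end{theorem}

It shows that a collision of $N$ aggregates separates two stable types of blowup.

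\begin{corollary}\label{thr}
Let $N\ge2$ and $8\pi N<M\le8\pi(N+1)$. The $N$-symmetric data of mass $M$ split into three nonempty classes, on which the atomic part of $u(\tbl)$ is, respectively,
$$8\pi\delta_0,\qquad 8\pi\sum_{l=0}^{N-1}\delta_{\omega^la}\ \text{ with some }a\ne0,\qquad 8\pi N\delta_0.$$
The first two classes are relatively open in $L^1(\R^2)$. Hence each continuous path of such data joining them meets the third class.
\end{corollary}

For $N=2$, a threshold behavior of this kind was conjectured in \cite[Sec.~1.2]{CGMN2} near the solution constructed there. We make no claim on the finer part of that conjecture, namely that the threshold is a Lipschitz hypersurface.

The proofs use the weight function of \cite{BKZ} and the scaling
\begin{equation}\label{scale}
u_\lambda(x,t)=\lambda^2u(\lambda x,\lambda^2t),
\end{equation}
which preserves the system and the mass. The main estimate (Proposition \ref{growth}) says that any excess of a suitably centered local moment over $8\pi$ grows exponentially. On the other hand, an atom of $u(\tbl)$ is always surrounded by a polynomially large amount of mass (Proposition \ref{lower}). So nearby solutions cannot live much longer than $u$, which is Theorem \ref{cont}. We then consider a finite dimensional family of nearly singular data. On this family the map $u_0\mapsto u(\tbl)$ is continuous and weakly close to the identity, and a degree modulo $2$ shows that it reaches the desired configuration.

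This scheme has relatives in other problems. For semilinear heat equations, the continuity of the blowup time is tied to complete blowup \cite{BaC}, and Merle \cite{Me} prescribed blowup points by a degree argument. Our family of data is modeled on the formal barycenters of \cite{BCo,DM}.

\subsection*{Notations.}
Integrals without limits are taken over $\R^2$. Open and closed discs are denoted by $B(a,r)$ and $\cB(a,r)$, and $B=B(0,1)$. We identify densities with measures and write $u(A,t)$ for the mass of $u(t)$ in a set $A$, also for $t=\tbl$. The symbol $\wk$ means convergence against continuous compactly supported functions. If the limit has the same total mass as the members of the sequence, then the sequence is tight and bounded continuous test functions are allowed.

\section{Proof of the necessary conditions}

We use two known facts about problem \eqref{equ}--\eqref{ini}.

\begin{itemize}
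\item[(A)] (See \cite{W} and \cite[Sec.~3]{BC}.) The solution belongs to ${\mathcal C}([0,\tbl);L^1)$ and is classical for $t>0$. If $u_0^n\to u_0$ in $L^1$ and $t<\tbl$, then $\tbl^n>t$ for large $n$, and $u^n(t)\to u(t)$ in $L^1$.
\item[(B)] (See \cite{BZ}.) If $u_0$ has mass $M$, and mass at most $8\pi-\e$ in each disc of radius $\delta$, then $\tbl$ is bounded below by a positive number depending only on $M$, $\e$, $\delta$.
\end{itemize}
Nonzero solutions are strictly positive for $t>0$ by the strong maximum principle.

\subsection{Local moments}

Let $u$ have mass at most $M$. For a compactly supported $\phi$ with Lipschitz gradient, the usual symmetrization gives
\begin{equation}\label{weak}
\ddt\int\phi u\dx=\int u\Delta\phi\dx-\frac1{4\pi}\iint\frac{(x-y)\cdot(\nabla\phi(x)-\nabla\phi(y))}{|x-y|^2}u(x)u(y)\dx\dy.
\end{equation}
Therefore
\begin{equation}\label{lip}
\left|\int\phi\,u(t)\dx-\int\phi\,u(s)\dx\right|\le\Big(2M+\frac{M^2}{4\pi}\Big){\rm Lip}(\nabla\phi)\,|t-s|.
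\end{equation}
This proves the existence of $u(\tbl)$ when $\tbl<\infty$. Taking for $\phi$ a cut-off function, we get a constant $C_M$ such that
\begin{equation}\label{L}
u(\cB(a,r),t)\le u(B(a,2r),s)+C_M\frac{|t-s|}{r^2}\qquad\text{for all }s,t\in[0,\tbl].
\end{equation}
Letting $r\to\infty$ we see that $u(\tbl)$ has the same mass as $u_0$.

As in \cite{BKZ}, we work with the weight
$$\psi=h^2,\qquad h(x)=(1-|x|^2)_+.$$
We have $\nabla\psi=-4h(x)x$, and $\Delta\psi=16|x|^2-8=8-16h$ in $B$. So \eqref{weak} becomes
\begin{equation}\label{mom}
\ddt\int\psi u\dx=\int_B(16|x|^2-8)u\dx+\frac1\pi\iint K(x,y)u(x)u(y)\dx\dy,
\end{equation}
where
$$K(x,y)=\frac{(x-y)\cdot(h(x)x-h(y)y)}{|x-y|^2}.$$
The map $x\mapsto h(x)x$ has Lipschitz constant $2$, hence $|K|\le2$. The kernel $K$ vanishes if $x,y\notin B$, and tends to $0$ as $|x|+|y|\to\infty$. Writing
$$h(x)x-h(y)y=\tfrac12(h(x)+h(y))(x-y)+\tfrac12(h(x)-h(y))(x+y),$$
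we find
\begin{equation}\label{Kin}
K(x,y)=1-\frac{|x|^2+|y|^2}2-\frac{\big((x-y)\cdot(x+y)\big)^2}{2|x-y|^2}\qquad\text{for }x,y\in B.
\end{equation}

\begin{definition}
Let $u^n$ be solutions of mass at most $M$ on a compact interval $I$, whose right end may be their blowup time. If $u^n(t)\wk\nu_t$ for all $t\in I$, we call $(\nu_t)_{t\in I}$ a {\em limit flow}.
\end{definition}

By \eqref{lip} and the Arzel\`a--Ascoli theorem, each such sequence has a subsequence converging to a limit flow, and then $u^n(t_n)\wk\nu_t$ whenever $t_n\to t$. Limit flows inherit \eqref{lip}, hence also \eqref{L}, so their total mass is constant in time. The following property is known, cf.\ \cite[Sec.~5]{CLW}.

\begin{lemma}\label{atoms}
Let $(\nu_t)$ be a limit flow on $[t_1,t_2]$, and let $\nu_{t_0}$ have an atom of mass $m>0$. If $t_0<t_2$, then $m\le8\pi$. If $t_0>t_1$, then $m\ge8\pi$.
\end{lemma}

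\begin{proof}
Move the atom to the origin and $t_0$ to $0$. Applying \eqref{scale} with $\lambda\to0$ and choosing a diagonal sequence, we may assume that $\nu_0=m\delta_0$, the interval being $[0,1]$ in the first case and $[-1,0]$ in the second. Then each $\nu_t$ has mass $m$, so
$$w(t):=\int\psi\dd\nu_t\le m=w(0).$$
Let $w_n(t)=\int\psi u^n(t)\dx$. For any interior points $t_n\to0$ we have $u^n(t_n)\wk m\delta_0$. Since $K$ is bounded, vanishes at infinity and tends to $1$ at $(0,0)$, formula \eqref{mom} gives $w_n'(t_n)\to m(m-8\pi)/\pi$. Thus $w_n'(t)$ is arbitrarily close to this number for all large $n$ and small $|t|$, and this number is the one-sided derivative of $w$ at $0$. As $w$ has a maximum at $0$, both inequalities follow.
\end{proof}

We recover in this way \cite[Prop.~3.1]{BKZ}: for solutions of mass at most $M$,
\begin{equation}\label{uniform}
u(B(a,\lambda),0)\ge8\pi+\e\quad\Longrightarrow\quad\tbl\le\lambda^2\,\Theta(M,\e)
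\end{equation}
with a finite $\Theta(M,\e)$, which can be taken nonincreasing in $\e$. Indeed, otherwise rescaling would produce a limit flow on $[0,1]$ with an atom of mass at least $8\pi+\e$ at $t=0$.

\subsection{Mass carried by moving discs}

The next lemma is a variant of the estimate for the spread of mass in \cite[Prop.~3.9]{BKZ}. Symmetry is replaced by local smallness, and the weight is allowed to move.

\begin{lemma}\label{move}
Let $u$ have mass at most $M$. Let $a(t)\in\R^2$ and $r(t)>0$ be Lipschitz on $[t_1,t_2]\subset[0,\tbl]$, with
$$r\,(|a'|+|r'|)\le A\qquad\text{and}\qquad u(B(a(t),2r(t)),t)\le\pi.$$
Then $w(t)=\int\psi\big(\frac{x-a(t)}{r(t)}\big)u(x,t)\dx$ satisfies, with $C=C(M,A)$,
$$w(t_2)\ge w(t_1)\exp\Big(-C\int_{t_1}^{t_2}r(t)^{-2}\dd t\Big).$$
\end{lemma}

\begin{proof}
We show that $r^2w'\ge-Cw$ at almost every time. By translation and scaling we may assume that $a=0$ and $r=1$ at this time. The motion of the weight contributes at least $-4A\int hu\dx$ to $w'$. In the last term of \eqref{mom}, the pairs $x,y\in B(0,2)$ contribute at least
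$$-\frac1\pi\cdot2\cdot2\,u(B,t)\,u(B(0,2),t)\ge-4\int_Bu\dx.$$
For $x\in B$ and $|y|\ge2$ we have $|K|\le h(x)$, so the other pairs contribute at least $-\frac{2M}\pi\int hu\dx$. With $L=16+4A+2M/\pi$ we obtain
$$w'\ge\int_B(4-Lh)u\dx\ge-\frac{L^2}{16}\int h^2u\dx,$$
because $(2-Lh/4)^2\ge0$.
\end{proof}

\begin{proposition}\label{lower}
Let $\tbl<\infty$ and $x_0\in\R^2$. There are $c,\kappa>0$ such that
$$u\big(B(x_0,R)\setminus\{x_0\},\tbl\big)\ge cR^\kappa\qquad\text{for all small }R>0.$$
\end{proposition}

\begin{proof}
Let $x_0=0$, let $\mathbf e$ be a unit vector, and put $\alpha=\pi/(2C_M)$. Choose $r_0$ with $u(B(0,9r_0)\setminus\{0\},\tbl)\le\pi/2$ and $t_0:=\tbl-\alpha r_0^2>0$. Since $B(5r\mathbf e,4r)\subset B(0,9r)\setminus\{0\}$, inequality \eqref{L} gives
$$u(B(5r\mathbf e,2r),t)\le\pi\qquad\text{if}\quad r\le r_0\ \text{ and }\ 0\le\tbl-t\le\alpha r^2.$$
For $0<\varrho<r_0$ we apply Lemma \ref{move} on $[t_0,\tbl]$ with
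$$r(t)=\max\big\{\varrho,\sqrt{(\tbl-t)/\alpha}\,\big\},\qquad a(t)=5r(t)\mathbf e,\qquad A=3/\alpha.$$
Here $\int_{t_0}^{\tbl}r^{-2}\dd t=\alpha(1+2\log(r_0/\varrho))$, while $w(t_0)$ is positive and independent of $\varrho$. Hence
$$u\big(B(0,6\varrho)\setminus\{0\},\tbl\big)\ge w(\tbl)\ge w(t_0)\,{\rm e}^{-C\alpha}(\varrho/r_0)^{2C\alpha},$$
which is the claim.
\end{proof}

\subsection{Quantization of mass}

\begin{proof}[Proof of the necessity in Theorem \ref{main}.]
Let $\mu=u(\tbl)$, which is an $N$-symmetric measure. If $\mu$ had no atoms, then all discs of some radius $2\delta$ would have $\mu$-measure at most $\pi$. By \eqref{L}, $u(B(a,\delta),t)\le2\pi$ for all $a$ and all $t$ close to $\tbl$, and (B) would continue the solution past $\tbl$. So $\mu$ has an atom.

Let $a$ be any atom of $\mu$, and $m$ its mass. For a suitable sequence $\lambda_n\to0$, the solutions $u^n(x,t)=\lambda_n^2u(a+\lambda_nx,\tbl+\lambda_n^2t)$ converge to a limit flow on $[-2,0]$ with $\nu_0=m\delta_0$. The measure $\nu_{-1}$ has mass $m$. By Lemma \ref{atoms}, each of its atoms has mass $8\pi$, so they form a finite set $S$. We claim that $\nu_{-1}$ is supported on $S$.

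Suppose that $x_1\in{\rm supp\,}\nu_{-1}\setminus S$. Choose $x_2$ so that the segment $[x_1,x_2]$ misses $S$, and so far away that $\varrho=|x_2|/3$ satisfies $\varrho\ge2$ and $C_M\varrho^{-2}<\pi$. Since $u^n(B(x_2,2\varrho),0)\to0$, inequality \eqref{L} gives, for large $n$,
$$u^n(B(x_2,2),t)\le\pi\qquad\text{for }-1\le t\le0.$$
By compactness there is $r\le1$ with $\nu_{-1}(\cB(x,4r))<\pi/2$ for all $x\in[x_1,x_2]$. For large $n$ the same bound holds for $u^n(-1)$, uniformly on the segment. By \eqref{L} there is $\delta\in(0,1)$ such that, for large $n$,
$$u^n(B(x,2r),t)\le\pi\qquad\text{for }x\in[x_1,x_2],\ -1\le t\le-1+\delta.$$
We use Lemma \ref{move} with the constant radius $r$ and with a center which runs from $x_1$ to $x_2$ during $[-1,-1+\delta]$ and then rests. The constants do not depend on $n$, so for some $c>0$
$$\int\psi\Big(\frac{x-x_2}r\Big)\dd\nu_0\ge c\int\psi\Big(\frac{x-x_1}r\Big)\dd\nu_{-1}>0.$$
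This contradicts $\nu_0=m\delta_0$, and the claim is proved.

Thus $m=8\pi\,\#S$. If $a=0$, the set $S$ is $N$-symmetric, so $\#S\equiv0$ or $1\pmod N$. Finally, $\mu$ has finitely many atoms, so its nonatomic part is nonzero by Proposition \ref{lower}. This gives the last, strict inequality in \eqref{adm}.
\end{proof}

\section{Continuity of the blowup time}

For radial solutions, the moment $w=\int\psi u\dx$ obeys $\pi w'\ge w(w-8\pi)$, see \cite[Sec.~2]{BKZ}. We need a substitute without symmetry. It must contain no additive error term, because the excess $w-8\pi$ will be very small. Such an inequality holds if the center of the weight is chosen so as to maximize the moment.

\begin{lemma}\label{centered}
Suppose that $\int h(x)x\,u(x,t)\dx=0$ at some time $t\in(0,\tbl)$, and put
$$m=\int_Bu\dx,\qquad V=\int_B|x|^2u\dx,\qquad E=\int_{\R^2\setminus B}|y|^{-2}u\dy.$$
Then, at this time,
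$$\pi\ddt\int\psi u\dx\ge(m-8\pi)(m-2V)-V^2-4VE.$$
\end{lemma}

\begin{proof}
The first term in \eqref{mom} equals $-8(m-2V)$. By \eqref{Kin}, we have $K\ge1-|x|^2-|y|^2-x\cdot y$ on $B\times B$. The assumption means that $\int_Bx\,u\dx=\int_B|x|^2x\,u\dx$, so this vector has length at most $V$. Therefore
$$\iint_{B\times B}K(x,y)u(x)u(y)\dx\dy\ge m(m-2V)-V^2.$$
For $x\in B$ and $y\notin B$ we have $K=h(x)x\cdot(x-y)/|x-y|^2$. By the assumption, adding $h(x)x\cdot y/|y|^2$ to this kernel does not change its integral over such pairs. Since
$$\left|\frac{x-y}{|x-y|^2}+\frac y{|y|^2}\right|=\frac{|x|}{|x-y|\,|y|}\qquad\text{and}\qquad|x-y|\ge|y|(1-|x|)\ge\frac12|y|h(x),$$
the modified kernel is bounded in modulus by $2|x|^2|y|^{-2}$. So the two mixed regions contribute at least $-4VE$ to the double integral. It remains to add the three estimates.
\end{proof}

\begin{proposition}\label{growth}
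Let $u$ have mass at most $M$, where $M>8\pi$, and let $0<t_1<t_2<\tbl$. Suppose that, for some $\varrho>0$ and all $t\in[t_1,t_2]$,
\begin{equation}\label{trap}
u(B(0,\varrho),t)\ge2\qquad\text{and}\qquad u(B(0,3\varrho),t)\le8\pi+1.
\end{equation}
Then for each $0<R\le\varrho/\sqrt M$
$$\int\psi\Big(\frac xR\Big)u(x,t_1)\dx\le8\pi+{\rm e}^{-(t_2-t_1)/R^2}.$$
\end{proposition}

\begin{proof}
Put
$$w_a(t)=\int\psi\Big(\frac{x-a}R\Big)u(x,t)\dx,\qquad W(t)=\max_{|a|\le2\varrho}w_a(t).$$
The function $W$ is Lipschitz by \eqref{lip}. Since $R<\varrho$, the discs $B(a,R)$ lie in $B(0,3\varrho)$, and $W\le8\pi+1$.

Let $t\in(t_1,t_2)$ be a point of differentiability of $W$ with $W(t)\ge8\pi$, and let $a$ be a maximizer at that time. The set $B(0,3\varrho)\setminus B(a,R)$ carries mass at most $1$, so $B(a,R)$ meets $B(0,\varrho)$. Hence $|a|<2\varrho$, and the gradient of $w_a(t)$ with respect to $a$ vanishes. After translating $a$ to $0$ and rescaling $R$ to $1$, this is the hypothesis of Lemma \ref{centered}. In the notation of that lemma, the inequality $1-\psi\ge|x|^2$ on $B$ gives $V\le m-W$. Therefore
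$$V\le1,\qquad m-8\pi\ge W-8\pi+V,\qquad m-2V\ge8\pi-2.$$
Treating separately the mass inside and outside of $B(0,3\varrho)$, we also get $E\le1+MR^2\varrho^{-2}\le2$. The nonnegative function $W-w_a$ vanishes at $t$, so $W'(t)=w_a'(t)$, and
$$\pi R^2W'(t)\ge(8\pi-2)(W-8\pi+V)-9V\ge\pi(W(t)-8\pi).$$
If $W(t_1)\le8\pi$, there is nothing to prove. Otherwise $W$ stays above $8\pi$, and
$$1\ge W(t_2)-8\pi\ge(W(t_1)-8\pi)\,{\rm e}^{(t_2-t_1)/R^2}.$$
Since $w_0\le W$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cont}.]
Let $M$ bound the masses of all the solutions, and let $\mu=u(\tbl)$. By (A), $\liminf\tbl^n\ge\tbl$. Using (A) at a time $s<\tbl$, then \eqref{lip}, and letting $s\to\tbl$, we see that
\begin{equation}\label{conv}
u^n(t_n)\wk\mu\qquad\text{whenever}\quad t_n\le\tbl^n\ \text{ and }\ t_n\to\tbl.
\end{equation}
So it suffices to exclude that $\tbl^n>\tbl+\delta$ along a subsequence, for some $\delta>0$.

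In that case, by \eqref{conv}, $\mu$ is the value of a limit flow on $[0,\tbl+\delta]$ at the interior time $\tbl$. We know that $\mu$ has an atom, say at the origin. By Lemma \ref{atoms}, its mass is exactly $8\pi$. Choose $\varrho$ with $\mu(\cB(0,6\varrho))<8\pi+\frac12$. For large $n$ we have
$$u^n(B(0,\varrho/2),\tbl)\ge3\qquad\text{and}\qquad u^n(B(0,6\varrho),\tbl)\le8\pi+\tfrac12.$$
By \eqref{L}, after decreasing $\delta$, all these $u^n$ satisfy \eqref{trap} on $[\tbl,\tbl+\delta]$. We apply Proposition \ref{growth} and let $n\to\infty$. Since $\psi\ge\frac9{16}$ on $B(0,\frac12)$, we obtain for all small $R$
$$\frac9{16}\,\mu\big(B(0,R/2)\setminus\{0\}\big)\le\int\psi\Big(\frac xR\Big)\dd\mu-8\pi\le{\rm e}^{-\delta/R^2}.$$
This contradicts Proposition \ref{lower}.
\end{proof}

\section{Blowup with prescribed concentration of mass}

\subsection{A parity lemma}

Our initial data will not change when their bumps are relabeled, so we count orbits of zeros rather than zeros. The following is the classical argument for the degree modulo $2$, cf.\ \cite{Mi}, adapted to this situation.

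\begin{lemma}\label{parity}
Let $\Gamma$ be a finite group of linear isometries of a Euclidean space $X$. Assume that the set $F$ of points with a nontrivial stabilizer lies in a finite union of subspaces of codimension at least $2$. Let $\Omega$ be a relatively open, $\Gamma$-invariant subset of $X\times[0,1)$, and let $G:\Omega\to X$ be continuous, with $G(\gamma z,s)=G(z,s)$ for all $\gamma\in\Gamma$. Suppose that the zeros of $G(\cdot,0)$ form one orbit $\Gamma z_*$, where $z_*\notin F$, and that $G(z,0)=z-z_*$ for $z$ near $z_*$. Then $G^{-1}(0)$ is not compact.
\end{lemma}

\begin{proof}
Suppose that it is compact. Setting $G(z,s)=G(z,0)$ for $s<0$, we extend $G$ to an open subset of $X\times\R$. Its zeros with $s\ge-1$ form a compact set; let $U$ be the open $\delta$-neighborhood of this set in $X\times[-1,\infty)$. We take $\delta<\frac12$ so small that $\overline U$ lies in the domain of $G$, the balls of radius $2\delta$ about the points $\gamma z_*$ are disjoint, and $G(z,0)=z-z_*$ for $|z-z_*|<2\delta$. There is $\eta\in(0,\delta)$ with $|G|\ge2\eta$ on $\overline U\setminus U$.

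Convolving $G$ with a radial mollifier, we get a smooth $\Gamma$-invariant map $\widetilde G$ near $\overline U$ with $|\widetilde G-G|<\eta$. The slice $U\cap\{s=-1\}$ consists of the balls $|z-\gamma z_*|<\delta$. On them $\widetilde G(z,-1)=\gamma^{-1}z-z_*$, because the mollification preserves affine maps.

The image of $U\cap(F\times\R)$ under $\widetilde G$ is a null set in $X$, by the assumption on the codimension. By Sard's theorem, $\widetilde G$ has a regular value $y$ outside this image with $|y|<\eta$. Then $U\cap\widetilde G^{-1}(y)$ is a compact one-dimensional manifold with the boundary $\Gamma(z_*+y)\times\{-1\}$, and $\Gamma$ acts freely on it. The quotient is a compact one-dimensional manifold with exactly one boundary point, which is impossible.
\end{proof}

\subsection{A family of nearly singular initial data}

Fix $N$, $M$ and a measure $\sigma$ satisfying \eqref{adm}. For $p\in\C$ let $[p]=\sum_{l=0}^{N-1}\delta_{\omega^lp}$; in particular, $[0]=N\delta_0$. By \eqref{adm} we can write $\sigma=8\pi D_{\bq}$, where
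$$D_{\bq}=k_0\delta_0+\sum_{j=1}^\ell[q_j],\qquad\bq=(q_1,\dots,q_\ell)\in\C^\ell,\qquad k_0\in\{0,1\},$$
and $k_0=0$ if $N=1$. The points $q_j$ may coincide or vanish. The number $Q=k_0+N\ell$ satisfies $8\pi Q<M$. In this subsection we assume that $\ell\ge1$.

Call $\bp\in\C^\ell$ {\em simple} if $D_{\bp}$ is supported on $Q$ distinct points. The other $\bp$ form a finite union of complex hyperplanes $L$, given by $p_i=\omega^lp_j$ for $i\ne j$ and, if $N\ge2$, by $p_j=0$. Choose $\bq^0$ outside all the proper real subspaces $L+\R\bq$. Then
\begin{equation}\label{path}
\bq(s)=(1-s)\bq^0+s\bq\quad\text{is simple for all }0\le s<1.
\end{equation}

Let $J=\{1,\dots,\ell\}$ if $k_0=0$, and $J=\{0,1,\dots,\ell\}$ if $k_0=1$. In the latter case we set $p_0=q_0(s)=0$. The space of parameters is
$$X=\C^\ell\times H,\qquad H=\Big\{\tau\in\R^J:\ \sum_{j\in J}\tau_j=0\Big\}.$$
With $z=(\bp,\tau)\in X$ we associate the weights and the measure
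$$\theta_j=\Big(1+\tau_j-\max_{i\in J}\tau_i\Big)_+,\qquad D_z=k_0\theta_0\delta_0+\sum_{j=1}^\ell\theta_j[p_j],$$
where the first term is absent if $k_0=0$. Note that $\max_j\theta_j=1$. The mass $|D_z|$ of $D_z$ is at most $Q$, with equality only for $\tau=0$.

Let $\Gamma$ be the group of isometries of $X$ generated by the permutations of the pairs $(p_j,\tau_j)$, $1\le j\le\ell$, and by the multiplications of a single $p_j$ by $\omega$. Clearly, $D_{\gamma z}=D_z$. If $(\bp,\tau)$ has a nontrivial stabilizer, then $\bp$ is not simple, so $\Gamma$ satisfies the assumption of Lemma \ref{parity}. Comparing the masses, we see that for every $\bp\in\C^\ell$
\begin{equation}\label{orbit}
D_z\ge D_{\bp}\quad\Longleftrightarrow\quad z\in\Gamma(\bp,0).
\end{equation}

Let $P\subset X$ be the closed ball about $0$ of a radius $\varrho>\max_{0\le s\le1}|\bq(s)|$. Fix two smooth, radial, compactly supported probability densities: $\zeta$, supported in $B$, and $f$, vanishing on $B(0,\varrho+3)$. Write $\zeta_\lambda(x)=\lambda^{-2}\zeta(x/\lambda)$. Take $\e_0>0$ with $(8\pi+\e_0)Q\le M$, and a continuous function $\lambda(\e)\in(0,\e]$ on $(0,\e_0]$ such that $\lambda(\e)^2\Theta(M,\e)\le\e$. For $z\in P$ and $0<\e\le\e_0$ define
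\begin{equation}\label{data}
u_0^{z,\e}=(8\pi+\e)\,\zeta_{\lambda(\e)}\ast D_z+\big(M-(8\pi+\e)|D_z|\big)f.
\end{equation}
These data are nonnegative, smooth, compactly supported and $N$-symmetric, and have mass $M$. Let $\mu_{z,\e}$ be the corresponding blowup measure, and put
$$\mu_{z,0}=8\pi D_z+(M-8\pi|D_z|)f.$$

\begin{lemma}\label{family}
The map $(z,\e)\mapsto\mu_{z,\e}$ is weakly continuous on $P\times[0,\e_0]$, and its values form a tight family. Each $\mu_{z,\e}$ has an atom of mass at least $8\pi$. If $\e_0$ is small enough, then for all $\e\in[0,\e_0]$:
\begin{itemize}
\item[(a)] the atomic part of $\mu_{z,\e}$ has mass at most $8\pi Q$ for each $z\in P$;
\item[(b)] the inequality $\mu_{z,\e}\ge8\pi D_{\bq(s)}$ fails for all $z\in\partial P$ and $s\in[0,1]$.
\end{itemize}
\end{lemma}

\begin{proof}
For $\e>0$ the data \eqref{data} depend continuously in $L^1$ on $(z,\e)$, and Theorem \ref{cont} applies. Since one of the weights $\theta_j$ equals $1$, estimate \eqref{uniform} shows that the blowup time is at most $\e$. If $z_n\to z$ and $\e_n\searrow0$, then $u_0^{z_n,\e_n}\wk\mu_{z,0}$, and so $\mu_{z_n,\e_n}\wk\mu_{z,0}$ by \eqref{lip}. As $\mu_{z,0}$ is continuous in $z$, the continuity is proved. Tightness follows, since the parameter set is compact and all the masses equal $M$. The required atom exists by the necessity part of Theorem \ref{main} if $\e>0$, and because $\max_j\theta_j=1$ if $\e=0$.

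Assertion (a) is clear for $\e=0$. Suppose that it fails for $(z_n,\e_n)\to(z,0)$. By the quantization, $\mu_{z_n,\e_n}\ge8\pi\sum_{i=1}^{Q+1}\delta_{a_i^n}$ with some, not necessarily distinct, points $a_i^n$. They are bounded by tightness. In the limit, the atomic part of $\mu_{z,0}$ has mass at least $8\pi(Q+1)$, which is false.

Similarly, if (b) fails for arbitrarily small $\e$, then $D_z\ge D_{\bq(s)}$ for some $z\in\partial P$ and $s\in[0,1]$. By \eqref{orbit}, $|z|=|\bq(s)|<\varrho$, a contradiction.
\end{proof}

\subsection{Proofs of the results on prescribed concentration}

\begin{proof}[Proof of the sufficiency in Theorem \ref{main}.]
If $\ell=0$, then $\sigma=8\pi\delta_0$, and any radial datum of mass $M$ will do. Indeed, the atomic part of its blowup measure satisfies \eqref{adm} for every order of symmetry, which leaves only $8\pi\delta_0$.

Let $\ell\ge1$. Fix $\e_0$ as in Lemma \ref{family}, write $\mu_z^s=\mu_{z,s\e_0}$, and consider
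$$Z=\big\{(z,s)\in P\times[0,1]:\ \mu_z^s\ge8\pi D_{\bq(s)}\big\}.$$
This set is compact and $\Gamma$-invariant. By (b), it is disjoint from $\partial P\times[0,1]$. By (a), for $(z,s)\in Z$ the atomic part of $\mu_z^s$ is {\em equal} to $8\pi D_{\bq(s)}$. So it suffices to find a point $(z,1)\in Z$; then $u_0^{z,\e_0}$ is the required initial condition. We suppose that there is no such point, and we construct a map $G$ as in Lemma \ref{parity} with $G^{-1}(0)=Z$.

\medskip
{\em Step 1. The domain.}
By \eqref{path}, for $(z,s)\in Z$ each atom of $\mu_z^s$ has mass exactly $8\pi$. Hence there is $r\in(0,1)$ such that on $Z$
\begin{equation}\label{nine}
\mu_z^s\big(\cB(q_j(s),3r)\big)<9\pi\qquad\text{for all }j\in J.
\end{equation}
Otherwise, by compactness, we would find a point of $Z$ with an atom of mass at least $9\pi$. Let $\Omega$ be the set of those $(z,s)\in{\rm int\,}P\times[0,1)$ for which \eqref{nine} holds and every atom of $\mu_z^s$ of mass at least $8\pi$ lies at a distance less than $r$ from ${\rm supp\,}D_{\bq(s)}$. By weak continuity and tightness, the failure of either condition is preserved in the limit. So $\Omega$ is relatively open in $X\times[0,1)$. It is $\Gamma$-invariant and contains $Z$.

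\medskip
{\em Step 2. The map.}
Fix a continuous function $\chi:[0,\infty)\to[0,1]$ equal to $0$ on $[0,\pi]$ and to $1$ on $[4\pi,\infty)$. For $(z,s)\in\Omega$ we abbreviate $\mu=\mu_z^s$ and $q_j=q_j(s)$, and define for $j\in J$
\begin{align*}
c_j&=q_j+\frac1{\pi r^2}\int_{B(q_j,2r)}(x-q_j)\,\chi\big(\mu(B(x,r))\big)\dx,\\
b_j&=\frac1{8\pi r}\int_0^r\min\big\{8\pi,\ \mu(B(c_j,\xi))\big\}\dd\xi.
\end{align*}
These are continuous functions of $(z,s)$ by dominated convergence, because $\mu(\partial B(x,r))=0$ for almost all $x$ and $\mu(\partial B(c_j,\xi))=0$ for almost all $\xi$. They have the following properties.
\begin{itemize}
\item[(i)] $b_j=1$ if and only if $\mu(\{c_j\})\ge8\pi$.
\item[(ii)] If $\mu(\{a\})\ge8\pi$ for some $a\in B(q_j,r)$, then $c_j=a$, and so $b_j=1$.
\item[(iii)] If $0\in J$, then $c_0=0$.
\end{itemize}
Property (i) is clear. In (ii), inequality \eqref{nine} shows that $\chi(\mu(B(x,r)))$ coincides on $B(q_j,2r)$ with the indicator function of the disc $B(a,r)\subset B(q_j,2r)$. In (iii) we have $N\ge2$, and $c_0=\omega c_0$ by symmetry.

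Let $\Pi$ be the orthogonal projection of $\R^J$ onto $H$, and put
$$G(z,s)=\Big((c_j-q_j)_{j=1}^\ell,\ \Pi\big((b_j)_{j\in J}\big)\Big)\in X.$$
The map $G$ is continuous. It depends on $z$ only through $\mu_z^s$, so $G(\gamma z,s)=G(z,s)$.

\medskip
{\em Step 3. The zeros.}
By (ii), on $Z$ we have $c_j=q_j$ and $b_j=1$ for all $j$, so $G=0$. Conversely, let $G(z,s)=0$. Together with (iii), this means that $c_j=q_j$ for all $j\in J$ and that all the numbers $b_j$ are equal. The measure $\mu$ has an atom of mass at least $8\pi$. By the definition of $\Omega$ and the symmetry of $\mu$, one such atom lies in some disc $B(q_i,r)$, so $b_i=1$ by (ii). Therefore all $b_j$ equal $1$, and $\mu(\{q_j\})\ge8\pi$ for all $j\in J$ by (i). Since $\mu$ is $N$-symmetric and $\bq(s)$ is simple, $\mu\ge8\pi D_{\bq(s)}$. Thus $G^{-1}(0)=Z$.

\medskip
{\em Step 4. The slice $s=0$.}
By \eqref{orbit}, the zeros of $G(\cdot,0)$ form the orbit of $z_*=(\bq^0,0)$, whose stabilizer is trivial. By \eqref{nine} at $(z_*,0)$, the disc $\cB(q_j,3r)$ contains no point of ${\rm supp\,}D_{\bq^0}$ other than $q_j$. Moreover, $f$ vanishes on this disc. Hence, for $z=(\bp,\tau)$ near $z_*$, the restriction of $\mu_z^0$ to this disc is $8\pi\theta_j\delta_{p_j}$, where $|p_j-q_j|<r$ and $\theta_j\ge\frac12$. It follows that
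$$c_j=p_j,\qquad b_j=\theta_j=1+\tau_j-\max_i\tau_i,$$
that is, $G(z,0)=(\bp-\bq^0,\tau)=z-z_*$.

Lemma \ref{parity} now says that $Z$ is not compact. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{sharp}.]
If $M\le8\pi N$, then \eqref{adm} gives $0<\sum_ak(a)<N$. This excludes atoms outside the origin and forces $k(0)=1$. If $M>8\pi N$, then the measure $8\pi N\delta_0$ satisfies \eqref{adm}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thr}.]
Here the last condition in \eqref{adm} reads $0<\sum_ak(a)\le N$. By Theorem \ref{main}, exactly the three listed types of atomic parts occur. The complement of the first class consists of the data with $u(\tbl)\ge8\pi[a]$ for some $a\in\C$. The complement of the second class consists of the data with $u(\tbl)\ge8\pi\delta_0$. Both sets are closed by Theorem \ref{cont} and tightness. Finally, a path joining two disjoint open sets cannot stay in their union.
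\end{proof}

\end{document}
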